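\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\HH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\capp}{Cap}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\begin{document}
\title{The spectral forms of Carleson's $\varepsilon^2$-conjecture for arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

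\begin{abstract}
Carleson's $\varepsilon^2$-function has two spectral analogues in $\R^d$. We prove that the weaker one, proposed by Allen, Kriventsov and Neumayer, implies rectifiability for arbitrary open sets and characterizes tangent points under the capacity density condition. This answers a question of Fleschler, Tolsa and Villa. We then prove that for $d\ge4$ the stronger one, the Friedland--Hayman deficit, characterizes the set on which the harmonic measures of two arbitrary disjoint domains are mutually absolutely continuous. For Jordan domains this characterization fails in exactly one dimension, $d=3$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega^\pm$ be the two sides of a Jordan curve in the plane, and let $I^\pm(x,r)$ be the longest arc of $\partial B(x,r)\cap\Omega^\pm$. The Carleson $\varepsilon$-function is
\[
\varepsilon(x,r)=\max_\pm\big|\pi-\HH^1(I^\pm(x,r))/r\big|.
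\]
It comes from the study of the harmonic measures $\omega^\pm$ of $\Omega^\pm$. These are mutually singular if and only if the tangent points have zero length \cite{BCGJ89}. Carleson conjectured, and Jaye, Tolsa and Villa \cite{JTV21} proved, that up to a set of zero length the tangent points are those where $\int_0^1\varepsilon(x,r)^2\,dr/r<\infty$. Thus this integral detects tangents, and it also decides whether $\omega^+\perp\omega^-$.

In higher dimensions, arc lengths are replaced by eigenvalues. From now on $\Omega^\pm$ are disjoint open subsets of $\R^d$, $n=d-1$, and $\bS$ is the unit sphere. The words ``null'' and ``a.e.'' refer to $\HH^n$ when applied to boundary points.

\begin{definition}[Spectral functions]
Let $\lambda^\pm(x,r)$ be the first Dirichlet eigenvalue of $V^\pm(x,r)=\{e\in\bS:x+re\in\Omega^\pm\}$, with value $\infty$ for the empty set. Define $\alpha^\pm\ge0$ by $\alpha^\pm(\alpha^\pm+d-2)=\lambda^\pm$. Set
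\[
a(x,r)=\min\{1,\alpha^++\alpha^--2\},\qquad
\delta(x,r)=\min\{1,|\lambda^+-n|+|\lambda^--n|\},
\]
\[
\cA=\Big\{x:\int_0^1a(x,r)\frac{dr}r<\infty\Big\},\qquad
\cS=\Big\{x:\int_0^1\delta(x,r)^2\frac{dr}r<\infty\Big\}.
\]
\end{definition}

The Friedland--Hayman inequality \cite{FH76} says that $a\ge0$. Moreover
\begin{equation}\label{e:compare}
\delta^2\lesssim a\lesssim\delta .
\end{equation}
The second inequality is immediate. For the first, see \cite{AKN21} and \cite[Section 1.3]{FTV24}. In particular $\cA\subset\cS$. In the plane $\delta\approx\varepsilon$, so $\cS$ is the literal extension of Carleson's set.

\begin{definition}[Tangent points]
For $\nu\in\bS$ and $0<t<1$, let $X^\pm(x,\nu,t)=\{y:\pm\nu\cdot(y-x)>t|y-x|\}$. We call $x$ a \emph{tangent point} if there is $\nu$ such that, for every $t$, we have $X^\pm(x,\nu,t)\cap B(x,r)\subset\Omega^\pm$ for some $r>0$.
\end{definition}

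Let $\capp$ denote Newtonian capacity. The set $\Omega=\Omega^+\cup\Omega^-$ satisfies the \emph{capacity density condition} (CDC) if $\capp(B(x,r)\setminus\Omega)\ge cr^{d-2}$ for all $x\in\partial\Omega$ and $r\le r_0$. Fleschler, Tolsa and Villa proved the following.

\begin{proposition}[\cite{FTV24,FTV25}]\label{p:FTV}
The set $\cA$ is $n$-rectifiable. Under the CDC, it agrees with the set of tangent points up to a null set.
\end{proposition}

Quantitative versions have followed. Casey \cite{Ca24} showed that power decay of $\varepsilon$ makes a Jordan curve $C^{1,\beta}$, and \cite{CET26,TW26} treat power decay in higher dimensions. Carleson measure conditions on Ahlfors regular boundaries are studied in \cite{CTV25}. We address two questions that Proposition \ref{p:FTV} leaves open.

The first concerns $\cS$. Allen, Kriventsov and Neumayer \cite[Section 2.2]{AKN22} proposed $\delta$ (without the truncation) as the higher dimensional $\varepsilon$-function, and asked under what assumptions its square function detects the rectifiable part of the boundary. Since $a\lesssim\delta^2$ is false in general, Proposition \ref{p:FTV} does not apply. The question is left open in \cite[Section 1.3]{FTV24} in the following form.

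\begin{problem}\label{prob}
Under the CDC, is a.e.\ point of $\cS$ a tangent point?
\end{problem}

\begin{theorem}\label{T1}
Let $\Omega^\pm\subset\R^d$, $d\ge3$, be arbitrary disjoint open sets. Then $\cS$ is $n$-rectifiable. Under the CDC, $\cS$ agrees with the set of tangent points up to a null set.
\end{theorem}

The second question is whether the square function still decides if $\omega^+\perp\omega^-$. Under capacity density assumptions, this follows from Proposition \ref{p:FTV} and \cite{AMT17}. For general domains, mutual absolute continuity implies rectifiability \cite{AMTV19}, but rectifiability is not sufficient and tangent points are not necessary. The appropriate substitute for tangents is modeled on Bishop's planar condition \cite{Bi91}.

\begin{definition}[Wiener tangent points]
We write $x\in\cT$ if there is $\nu$ such that, for every $t$ and both signs,
\[
\sum_{k\ge0}2^{k(d-2)}\capp\big(X^\pm(x,\nu,t)\cap B(x,2^{-k})\setminus\Omega^\pm\big)<\infty .
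\]
\end{definition}

When $\Omega^\pm$ are connected, we fix poles for $\omega^\pm$ and set
\[
\cP=\Big\{x:\limsup_{r\to0}r^{-2n}\,\omega^+(B(x,r))\,\omega^-(B(x,r))>0\Big\}.
\]

\begin{theorem}\label{T2}
Let $\Omega^\pm\subset\R^d$, $d\ge4$, be arbitrary disjoint domains. Then $\cA$, $\cT$ and $\cP$ agree up to null sets. There is a null set $Z$ such that $\omega^+$, $\omega^-$ and $\HH^n$ are mutually absolutely continuous on $\cA\setminus Z$, and $\omega^+\perp\omega^-$ on the complement of $\cA\setminus Z$. In particular,
\begin{equation}\label{e:criterion}
\omega^+\perp\omega^-\quad\Longleftrightarrow\quad\HH^n(\cA)=0 .
\end{equation}
\end{theorem}

The restriction on the dimension is necessary, and no integrated rate of decay can replace it. By a Jordan domain we mean the inside of a topological sphere; $\Omega^-$ is then the outside.

\begin{theorem}\label{T3}
Let $W:(0,1]\to(0,\infty)$ be continuous. There are a Jordan domain $\Omega^+\subset\R^3$ and a compact set $E\subset\partial\Omega^+$ with $\HH^2(E)>0$ such that
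\[
\int_0^1a(x,r)W(r)\,dr<\infty\quad\text{for all }x\in E,\qquad\text{but}\qquad\omega^+\perp\omega^- .
\]
\end{theorem}

For planar Jordan domains, \eqref{e:criterion} is known from \cite{BCGJ89,JTV21} (see also \cite{FTV25}). We obtain the following.

\begin{corollary}
Let $d\ge2$. The criterion \eqref{e:criterion} holds for all Jordan domains in $\R^d$ if and only if $d\ne3$.
\end{corollary}

We prove Theorems \ref{T1} and \ref{T2} in three lemmas. Let $\chi=1_{\Omega^+}-1_{\Omega^-}$. Let $\cJ$ be the set of points $x$ for which there is $\nu(x)\in\bS$ with
\begin{equation}\label{e:jump}
r^{-d}\int_{B(x,r)}\big|\chi(y)-\sgn(\nu(x)\cdot(y-x))\big|\,dy\longrightarrow0\qquad\text{as }r\to0 .
\end{equation}

\begin{lemma}\label{L1}
If $d\ge3$, then a.e.\ point of $\cS$ is in $\cJ$.
\end{lemma}

\begin{lemma}\label{L2}
\textup{(a)} If $d\ge3$ and the CDC holds, then a.e.\ point of $\cS$ is a tangent point.
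\textup{(b)} If $d\ge4$, then a.e.\ point of $\cA$ is in $\cT$.
\end{lemma}

\begin{lemma}\label{L3}
If $d\ge3$ and $\Omega^\pm$ are connected, then $\HH^n|_{\cT}\ll\omega^\pm$ and $\cP\subset\cA$.
\end{lemma}

Most of the work is in Lemmas \ref{L1} and \ref{L2}. Lemma \ref{L3} uses only classical potential theory. The main new ingredient is a stability estimate in $H^1(\bS)$ for the Friedland--Hayman inequality. It bounds the capacity of holes in $V^\pm$ away from the equator by $a$, where \cite{FTV24} gives bounds of order $\sqrt a$. By \eqref{e:compare}, the holes are then summable on $\cA$ and square summable on $\cS$. We do not use Proposition \ref{p:FTV}, but we borrow several ideas from its proof and indicate them where they occur.

Section \ref{s:prelim} contains the stability estimate. In Sections \ref{s:L1}, \ref{s:L2} and \ref{s:L3} we prove the three lemmas, and in Section \ref{s:T12} we deduce Theorems \ref{T1} and \ref{T2}. In Section \ref{s:T3} we prove Theorem \ref{T3}.

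\section{Preliminaries}\label{s:prelim}

From now on $d\ge3$. We write $y=(y',y_d)$, and $\sigma$ is normalized surface measure on $\bS$. A measure $\mu$ \emph{has growth} if $\mu(B(x,r))\le r^n$ for all $x,r$. Cubes are closed. A cube $Q$ has diameter $\ell_Q$, and $B_Q$ is the concentric ball of radius $\ell_Q$. The functions $\lambda^\pm(x,r)$ are upper semicontinuous, and we omit routine verifications of measurability.

For $s>0$, the Riesz capacity $C_s(K)$ is the reciprocal of the infimum of the energies $I_s(\mu)=\iint|y-z|^{-s}d\mu\,d\mu$ of probability measures on $K$. It is countably subadditive and continuous along decreasing sequences of compact sets. We have $\capp=C_{d-2}$ and
\begin{equation}\label{e:isocap}
|K|^{1-2/d}\lesssim\capp(K).
\end{equation}

Besides \eqref{e:compare}, we use the following results.
\begin{enumerate}
\item[(P1)] $\alpha^\pm\ge2(1-\sigma(V^\pm))$ \cite{FH76}.
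\item[(P2)] Let $u^\pm\ge0$ be continuous and subharmonic near $\overline{B(x,2R)}$, with $u^\pm(x)=0$ and $u^\pm=0$ off $\Omega^\pm$. Set $J(r)=\prod_\pm r^{-2}\int_{B(x,r)}|\nabla u^\pm|^2|y-x|^{2-d}dy$. Then
\[
J(r)\le J(R)\exp\Big(-2\int_r^Ra(x,t)\frac{dt}t\Big)\qquad(r<R),
\]
and $J(R)$ is bounded in terms of $R$ and $\sup_{B(x,2R)}u^\pm$ \cite{ACF84}; see also \cite[Section 1.2]{FTV24}.
\item[(P3)] If $\omega^\pm$ are mutually absolutely continuous on a Borel set of positive harmonic measure, then that set contains an $n$-rectifiable set $F$ with $\HH^n(F)>0$ on which $\omega^\pm$ and $\HH^n$ are mutually absolutely continuous \cite{AMTV19}.
\item[(P4)] The CDC implies, for some $s>d-3$, that $C_{s+1}(B(x,r)\setminus\Omega)\gtrsim r^{s+1}$ for all $x\in\partial\Omega$ and small $r$ \cite{Lw88}.
\item[(P5)] In a Lipschitz domain, harmonic measure and surface measure are mutually absolutely continuous \cite{Da77}.
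\end{enumerate}

By (P1), $\sigma(V^\pm)\ge\frac12-C\delta$. Since $V^\pm$ are disjoint,
\begin{equation}\label{e:mean}
\Big|\int_\bS\chi(x+re)\,d\sigma(e)\Big|\lesssim\delta(x,r).
\end{equation}
In the next two statements $x$ and $r$ are fixed. Call $v$ \emph{admissible} if $v=v^+-v^-$ with $0\le v^\pm\in C_c^\infty(V^\pm)$.

\begin{lemma}[Stability Lemma]
We have $\inf\|v-\nu\cdot e\|_{H^1(\bS)}^2\lesssim a$, where the infimum is over admissible $v$ and $\nu\in\bS$.
\end{lemma}

\begin{proof}
We may assume $a$ is small, since otherwise $v=0$ works. From \eqref{e:compare} and the identity $\lambda^\pm-n=d(\alpha^\pm-1)+(\alpha^\pm-1)^2$ we get
\[
|\lambda^+-\lambda^-|\lesssim\sqrt a,\qquad\lambda^++\lambda^--2n\lesssim a .
\]
Choose first eigenfunctions $0\le u^\pm\in H^1_0(V^\pm)$, scaled so that $u=u^+-u^-$ has $\int u=0$ and $\int u^2=1$. Write $u=p+w$, where $p$ is linear and $w$ is a sum of spherical harmonics of degree at least $2$. These have eigenvalues at least $2d>n$. Hence, with $m=\int(u^+)^2$,
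\[
c\|w\|_{H^1}^2\le\int|\nabla u|^2-n=\frac{\lambda^++\lambda^--2n}2+\Big(m-\frac12\Big)(\lambda^+-\lambda^-).
\]
Since $p$ is odd,
\[
|2m-1|=\Big|\int u|u|-p|p|\Big|\le\int(|u|+|p|)|w|\le2\|w\|_{L^2}.
\]
Thus $\|w\|_{H^1}^2\lesssim a+\sqrt a\,\|w\|_{H^1}$, and so $\|w\|_{H^1}^2\lesssim a$. In particular $p=b\,\nu\cdot e$ with $b\approx1$. Finally, $u/b$ is an $H^1$ limit of admissible functions.
\end{proof}

\begin{corollary}[Small Holes]\label{c:holes}
\textup{(a)} $\inf_\nu\int_\bS|\chi(x+re)-\sgn(\nu\cdot e)|\,d\sigma\lesssim a^{1/3}$.

\textup{(b)} Let $0<\rho\le1$, and let $s>0$ with $s\ge d-3$. Let $T\subset\bS\setminus V^+$ be compact, with $\rho$-neighborhood $T_\rho\subset\bS$. Then
\[
\sigma(T)+C_s(T)\lesssim_{\rho,s}a+\sigma(T_\rho\setminus V^+)^2 .
\]
The same holds for $V^-$.
\end{corollary}

\begin{proof}
Fix an admissible $v$ and $\nu\in\bS$, and let $\xi=\|v-\nu\cdot e\|_{H^1}$. It suffices to prove both bounds with $\xi^2$ in place of $a$.

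(a) Where $\chi(x+re)\neq\sgn(\nu\cdot e)$, we have $|v-\nu\cdot e|\ge|\nu\cdot e|$. This set therefore has measure $\lesssim t+\xi^2/t^2$ for every $t>0$. Take $t=\xi^{2/3}$.

(b) There is $c_0=c_0(\rho,d)>0$ such that, whenever $e_0\in\bS$ and $\nu\cdot e_0\le c_0$,
\[
\sigma\{e\in B(e_0,\rho):\nu\cdot e\le-c_0\}\ge2c_0 .
\]
The left side of (b) is bounded, so we may assume $\sigma(T_\rho\setminus V^+)\le c_0$ and $\xi^2<c_0^3$. Then $\nu\cdot e_0>c_0$ for all $e_0\in T$. Indeed, otherwise $v-\nu\cdot e\ge c_0$ on a subset of $V^+$ of measure at least $c_0$, and $\xi^2\ge c_0^3$.

As $v\le0$ on $T$, the smooth function $w=(\nu\cdot e-v)/c_0$ is at least $1$ on $T$. This gives $\sigma(T)\lesssim\xi^2$. The kernel of $(1-\Delta_\bS)^{-1}$ is $\lesssim|e-\tilde e|^{-s}$ by our choice of $s$. So every probability measure $\mu$ on $T$ satisfies $1\le\int w\,d\mu\lesssim\|w\|_{H^1}I_s(\mu)^{1/2}$, and $C_s(T)\lesssim\xi^2$.
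\end{proof}

The next lemma is essentially in \cite{DN21}.

\begin{lemma}\label{l:structure}
Up to a null set, $\cJ$ is a countable union of compact sets $E$ with the following property. After a rotation, $E$ lies in the graph $\Gamma$ of a $\frac1{100}$-Lipschitz function, and $\Gamma$ is differentiable at each $x\in E$ with upward normal $\nu(x)$.
\end{lemma}

\begin{proof}
Fix a small $\kappa>0$. Split $\cJ$ into countably many pieces, each with an associated $r_1>0$, so that the piece has diameter less than $r_1/2$, the oscillation of $\nu$ on it is at most $\kappa$, and the quantity in \eqref{e:jump} is at most $\kappa^{d+1}$ for $r\le r_1$. Let $x,y$ be in the same piece. The mean of $\chi$ on $B(y,\kappa|x-y|)$ is close to $0$, so this ball meets $x+\nu(x)^\perp$. Hence the piece lies in a graph of slope at most $3\kappa$. For fixed $x$, the same argument and \eqref{e:jump} give $\nu(x)\cdot(y-x)=o(|y-x|)$. So $\nu(x)$ is the normal at each density point of the piece where the graph is differentiable.
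\end{proof}

\section{Proof of Lemma \ref{L1}}\label{s:L1}

We first show that $\chi$ is nearly the sign function of a half-space on balls where $\cS$ has substantial measure. We then show that these half-spaces cannot keep rotating. Write
\[
A_rg(x)=\int_\bS g(x+re)\,d\sigma(e),\qquad M_rg(x)=\int_\bS g(x+re)\,e\,d\sigma(e).
\]
If $\mu$ has growth, $0<r_1<r_2<\infty$ and $g\in L^2(\R^d)$, then
\begin{equation}\label{e:smooth}
\int_{r_1}^{r_2}\!\!\int\big(|A_rg|^2+|M_rg|^2\big)\,d\mu\,dr\lesssim_{r_1,r_2}\|g\|_{H^{-1/4}}^2 .
\end{equation}
Indeed, since $d\ge3$, the Fourier transforms of $\sigma$ and $e\,\sigma$ are $O(|\xi|^{-1})$, so both operators map $H^{-1/4}$ to $H^{3/4}$. The Bessel kernel of order $3/2$ is $O(|y|^{3/2-d})$ and decays exponentially, so its translates have uniformly bounded $\mu$-integrals. Schur's test gives $\|h\|_{L^2(\mu)}\lesssim\|h\|_{H^{3/4}}$. This proves \eqref{e:smooth} for smooth $g$, and Fatou's lemma gives the general case.

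\begin{lemma}[Flatness Lemma]
Given $\theta,\tau\in(0,1)$, there is $\eta>0$ such that the following holds. Suppose $\mu$ has growth, $x\in\spt\mu$, $\mu(B(x,r))\ge\theta r^n$, and $\int_0^{r/\eta}\delta(y,s)^2\,ds/s\le\eta$ for all $y\in\spt\mu$. Then there is $\nu\in\bS$ with
\begin{gather}
\int_{B(x,r/\tau)}|\chi(y)-\sgn(\nu\cdot(y-x))|\,dy\le\tau^{d+1}r^d,\label{e:F1}\\
|\nu\cdot(y-x)|\le\tau r\qquad\text{for all }y\in\spt\mu\cap B(x,r/\tau).\label{e:F2}
\end{gather}
\end{lemma}

\begin{proof}
Suppose not. Take counterexamples $\chi_j,\mu_j$ with $x=0$, $r=1$ and $\eta_j\to0$. Along a subsequence, $\chi_j\to\chi_\infty$ weak$^*$ in $L^\infty$, and $\mu_j'=\mu_j|_{B(0,1)}$ converges weakly to a nonzero measure $\mu$ with growth. Let $X$ be the set of subsequential limits of points $y_j\in\spt\mu_j$. It contains $0$ and $\spt\mu$, so $\HH^n(X)>0$.

By Corollary \ref{c:holes}(a) and \eqref{e:compare}, $\chi_j(y_j+h)+\chi_j(y_j-h)\to0$ in $L^1_{\rm loc}(dh)$. Thus $\chi_\infty$ is odd about every point of $X$, and each element of $2X$ is a period of $\chi_\infty$. The periods form a closed subgroup of $\R^d$, hence a countable union of translates of a subspace. This subspace has dimension at least $n$. Therefore $\chi_\infty(y)=g(\nu\cdot y)$ for some $\nu\in\bS$ and $|g|\le1$. In particular
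\[
M_r\chi_\infty(y)=\nu\int_\bS g(\nu\cdot y+r\,\nu\cdot e)\,(\nu\cdot e)\,d\sigma(e)
\]
is continuous in $(y,r)$.

Let $c_d=\int|\nu\cdot e|\,d\sigma$, and restrict $r$ to a compact subinterval of $(0,\infty)$. By Corollary \ref{c:holes}(a), the $L^2(\mu_j'\times dr)$ norm of $|M_r\chi_j|-c_d$ tends to $0$. So does that of $M_r(\chi_j-\chi_\infty)$, by \eqref{e:smooth}, because $1_B(\chi_j-\chi_\infty)\to0$ in $H^{-1/4}$ for every ball $B$. Hence $|M_r\chi_\infty(y)|=c_d$ for all $y\in\spt\mu$ and $r>0$. This forces $g(t)=\pm\sgn(t-\nu\cdot y)$.

Since $\chi_\infty$ is odd about each point of $X\ni0$, we get $X\subset\nu^\perp$ and, after changing the sign of $\nu$ if necessary, $\chi_\infty(y)=\sgn(\nu\cdot y)$. Also $\int_B|\chi_j-\chi_\infty|=\int_B(1-\chi_j\chi_\infty)\to0$. Thus \eqref{e:F1} and \eqref{e:F2} hold for large $j$, a contradiction.
\end{proof}

Fix a radial function $0\le\varphi\in C_c^\infty(B(0,1))$ with $\varphi(0)>0$, and let $\varphi_r=r^{-d}\varphi(\cdot/r)$. For $f:\R^n\to\R$, write $\hat z=(z,f(z))$ and $\chi_f(y)=\sgn(y_d-f(y'))$. Estimates of the following type appear in \cite{JTV21,FTV25}.

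\begin{lemma}\label{l:fourier}
If $f$ has compact support and sufficiently small Lipschitz constant, then
\[
\int|\nabla f|^2\lesssim I(f):=\int_{\R^n}\int_0^\infty|\varphi_r*\chi_f(\hat z)|^2\,\frac{dr}r\,dz .
\]
\end{lemma}

\begin{proof}
Write $\int_0^h\varphi(w,t)\,dt=\psi(w)h+N(w,h)$, where $\psi(w)=\varphi(w,0)$. Then $N$ is even in $w$, odd in $h$, and $|\partial_hN|\lesssim h^2$. With $h(w)=(f(z+rw)-f(z))/r$,
\[
-\tfrac12\,\varphi_r*\chi_f(\hat z)=\int\psi(w)h(w)\,dw+\int N(w,h(w))\,dw .
\]
By Plancherel's theorem, the first term has norm $c\|\nabla f\|_2$ in $L^2(dz\,dr/r)$, with $c>0$.

Let $p=\int\psi(w)\nabla f(z+rw)\,dw/\int\psi$. Since $\int N(w,p\cdot w)\,dw=0$, the second term is at most $C\|\nabla f\|_\infty^2\int_{|w|\le1}|h(w)-p\cdot w|\,dw$. For $|w|\le1$, the map $f\mapsto h(w)-p\cdot w$ is a Fourier multiplier of size $\lesssim r^{-1}\min\{1,r^2|\xi|^2\}$. So the second term has norm $\lesssim\|\nabla f\|_\infty^2\|\nabla f\|_2$, and can be absorbed.
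\end{proof}

The next proof follows the stopping time scheme of \cite{DS91,Le99}, as do \cite{JTV21,FTV25}. The hypothesis controls the mean \eqref{e:mean}, but holes in $\Omega^\pm$ could cancel the contribution that bending of the boundary makes to this mean. Step 3 rules this out.

\begin{lemma}[Graph Lemma]
Given $c_1>0$, there is $\eta>0$ such that the following holds. Suppose $\mu$ has growth, $0\in E=\spt\mu\subset\overline{B(0,1)}$, $\mu(E)\ge c_1$, and $\int_0^{1000/\eta}\delta(x,r)^2\,dr/r\le\eta$ on $E$. Then $\mu$ charges a Lipschitz graph.
\end{lemma}

\begin{proof}
We choose small constants $\gamma,\theta,\tau,\eta$ in this order. Implicit constants depend only on $d$.

\emph{Step 1. Stopping.} For $x\in E$ and $0<r\le1000$, call $(x,r)$ \emph{dense} if $\mu(B(x,r))\ge\theta r^n$. The Flatness Lemma then gives a vector $\nu(x,r)$. Let $P(x,r)=x+\nu(x,r)^\perp$. All pairs with $r\ge3$ are dense, and we rotate so that $\nu(0,1000)=e_d$.

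Call $(x,r)$ \emph{good} if $(x,s)$ is dense and $|\nu(x,s)-e_d|\le\gamma$ for all $s\in[r,1000]$. In that case $P(x,r)$ is the graph of an affine function $L_{x,r}$ of slope at most $2\gamma$. By \eqref{e:F1}, each $(x,3)$ is good. Set
\[
\rho(x)=\inf\{r:(x,r)\text{ is good}\},\qquad D(z)=\inf_{x\in E}\big(|z-x'|+\rho(x)\big).
\]
Then $D$ is $1$-Lipschitz and $|z|-1\le D(z)\le|z|+3$.

Suppose $(x,r)$ and $(\tilde x,t)$ are dense, with $r\le t$ and $|x-\tilde x|\le t$. We claim that
\begin{equation}\label{e:planes}
\dist(y,P(\tilde x,t))\le3\tau t\qquad\text{for }y\in P(x,r)\cap B(x,2r).
\end{equation}
If $r\le\tau t$, this follows from \eqref{e:F2}. If $r>\tau t$, then \eqref{e:F1} for $(x,r)$ shows that $\chi$ has mean $O(\tau)$ on $B(y,\tau t)$. By \eqref{e:F1} for $(\tilde x,t)$, this ball meets $P(\tilde x,t)$.

\emph{Step 2. The graph.} We construct $f$, supported in $B(0,12)$, with
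\begin{gather}
|f|\lesssim\tau,\qquad\operatorname{Lip}f\lesssim\gamma,\qquad|\nabla^2f|\lesssim\tau/D\ \text{ on }\{D>0\},\label{e:f1}\\
|f-L_{x,r}|\lesssim\tau r\ \text{ on }B(x',r),\quad\text{for every good $(x,r)$ with }r\le500.\label{e:f2}
\end{gather}
Let $(x,r)$ and $(\tilde x,\tilde r)$ be good, and let $w\in B(x',r)$, $\tilde w\in B(\tilde x',\tilde r)$. Put $t=\min\{1000,r+\tilde r+|x-\tilde x|\}$. The pair $(\tilde x,t)$ is good, and \eqref{e:F2} gives $|x-\tilde x|\lesssim|x'-\tilde x'|+\tau t$. Hence $t\lesssim r+\tilde r+|w-\tilde w|$. Applying \eqref{e:planes} twice, we find a dimensional constant $K$ with
\[
|L_{x,r}(w)-L_{\tilde x,\tilde r}(\tilde w)|\le3\gamma|w-\tilde w|+K\tau(r+\tilde r).
\]
It follows that the $3\gamma$-Lipschitz function
\[
f_0(z)=\inf\big\{L_{x,r}(w)+K\tau r+3\gamma|z-w|:(x,r)\text{ good},\ w\in B(x',r)\big\}
\]
satisfies $|f_0-L_{x,r}|\le K\tau r$ on $B(x',r)$ for all good pairs. In particular $|f_0|\lesssim\tau$ on $B(0,1000)$.

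Take a Whitney partition of unity $\{\phi_i\}$ on $\{D>0\}$, subordinate to balls $B_i=B(z_i,D(z_i)/10)$ of bounded overlap. If $|z_i|\le10$, choose $x_i\in E$ with $|z_i-x_i'|+\rho(x_i)<2D(z_i)$, and let $L_i=L_{x_i,3D(z_i)}$. Otherwise let $L_i=0$. Then $|L_i-f_0|\lesssim\tau D$ on $2B_i\cap B(0,1000)$. Define $f=\sum\phi_iL_i$ on $\{D>0\}$ and $f=f_0$ on $\{D=0\}$.

Where $B_i$ and $B_j$ overlap, $|L_i-L_j|\lesssim\tau D$ and $|\nabla L_i-\nabla L_j|\lesssim\tau$. Also $|f-f_0|\lesssim\tau D$ on $B(0,1000)$. These bounds give \eqref{e:f1}. They also give \eqref{e:f2}, since $D\le2r$ on $B(x',r)$ when $(x,r)$ is good.

\emph{Step 3. The holes are square summable.} The function $D^*(y)=D(y')+|y_d-f(y')|$ is $2$-Lipschitz. Consider the maximal dyadic cubes $Q\subset\R^d$ with $100\ell_Q\le\inf_QD^*$. They cover $\{D^*>0\}$, and $D^*\le204\ell_Q$ on $Q$. The cubes $Q'$ that meet $B_Q$, written $Q'\sim Q$, are boundedly many and have comparable size. Let $b_Q$ be the mean of $|\chi-\chi_f|$ on $Q$. We claim that
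\begin{equation}\label{e:dust}
\sum_{\ell_Q\le1/30}b_Q^2\ell_Q^n\lesssim\tau^2+\eta/\theta .
\end{equation}

Let $\ell=\ell_Q\le1/10$. There is a good pair $(x,250\ell)$ such that $B(x',250\ell)$ contains the projection of $B_Q$. By \eqref{e:f2}, $\dist(x,Q)\lesssim\ell$. Then \eqref{e:F1} and \eqref{e:f2} give $b_Q\lesssim\tau$. There are $\lesssim\ell^{-n}$ cubes of diameter $\ell$, so each generation contributes $\lesssim\tau^2$ to the sum.

If $B_Q$ meets the graph, then $D\approx\ell_Q$ on the projection of $Q$. These projections have bounded overlap, so all such cubes together contribute $\lesssim\tau^2$.

Now suppose that $B_Q$ lies above the graph; the other side is symmetric. Let $G_Q=E\cap B(x,250\ell)$, so that $\mu(G_Q)\ge\theta\ell^n$. By \eqref{e:F2} and \eqref{e:f2}, $G_Q$ is within $C\tau\ell$ of the graph. Hence all distances between points of $G_Q$ and $Q$ lie in $[\ell/4,C\ell]$. For $y\in G_Q$, apply Corollary \ref{c:holes}(b) to $T=\{e:y+re\in Q\setminus\Omega^+\}$, with a neighborhood of small dimensional radius, and integrate in $r$. We obtain
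\[
b_Q\lesssim\int_{\ell/4}^{C\ell}\Big(\delta(y,r)+\big|A_r1_{B_Q\setminus\Omega^+}(y)\big|^2\Big)\frac{dr}r .
\]
Average this over $G_Q$ with respect to $\mu$. For the last term use \eqref{e:smooth}, rescaled, together with the Sobolev inequality $\|1_U\|_{H^{-1/4}}^2\lesssim|U|^{1+1/(2d)}$. Since $\ell^{-d}|B_Q\setminus\Omega^+|\lesssim\sum_{Q'\sim Q}b_{Q'}\lesssim\tau$, squaring gives
\[
b_Q^2\ell^n\lesssim\frac1\theta\int_{G_Q}\int_{\ell/4}^{C\ell}\delta(y,r)^2\frac{dr}r\,d\mu(y)+\frac{\tau^{1/d}}{\theta^2}\sum_{Q'\sim Q}b_{Q'}^2\ell_{Q'}^n .
\]
The regions $G_Q\times[\ell_Q/4,C\ell_Q]$ have bounded overlap. Let $\Sigma_t$ be the part of the sum in \eqref{e:dust} with $\ell_Q\ge t$. It is finite, and
\[
\Sigma_t\lesssim\tau^2+\eta/\theta+\tau^{1/d}\theta^{-2}(\Sigma_t+\tau^2).
\]
For small $\tau$ we absorb $\Sigma_t$ and let $t\to0$. This proves \eqref{e:dust}.

\emph{Step 4. The graph has small energy.} We estimate $I(f)$. The formula in the proof of Lemma \ref{l:fourier} gives $\|\varphi_r*\chi_f(\hat z)\|_{L^2(dz)}\lesssim\|f\|_2/r$, so the range $r\ge1$ contributes $\lesssim\tau^2$. For $r\le1$, only $|z|\le13$ matters.

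The convolution $\varphi_r*\chi_f(\hat z)$ vanishes when $f$ is affine. By \eqref{e:f1}, it is therefore $O(\tau r/D(z))$ for $r\le D(z)/2$. By \eqref{e:f2}, it is $O(\tau)$ for $D(z)/2\le r\le1$. So the range $r\le\min\{1,D(z)/\tau\}$ contributes $\lesssim\tau^2\log(1/\tau)$.

For $D(z)/\tau<r\le1$, choose $x\in E$, independent of $r$, with $|\hat z-x|\lesssim D(z)$. This is possible by \eqref{e:f2} and the compactness of $E$. Then
\[
|\varphi_r*\chi_f(\hat z)|\lesssim|\varphi_r*\chi(x)|+\frac{D(z)}r+r^{-d}\int_{B(\hat z,r)}|\chi-\chi_f| .
\]
By \eqref{e:mean}, the square of the first term is $\lesssim r^{-d}\int_0^r\delta(x,s)^2s^{d-1}ds$, so this term contributes $\lesssim\eta$. The second contributes $\lesssim\tau^2$. On $B(\hat z,r)$ we have $D^*\le3r$, so the cubes meeting this ball have $\ell_Q\le r/30$. By Cauchy--Schwarz, the square of the third term is $\lesssim r^{-d}\sum b_Q^2\ell_Q^d$, summed over these cubes. Its contribution is thus
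\[
\lesssim\sum_{\ell_Q\le1/30}b_Q^2\ell_Q^d\int_{\ell_Q}^\infty r^{n-d}\frac{dr}r=\sum_{\ell_Q\le1/30}b_Q^2\ell_Q^n .
\]
Fix $\gamma$ so small that Lemma \ref{l:fourier} applies. We conclude that
\begin{equation}\label{e:energy}
\int|\nabla f|^2\lesssim\tau^2\log(1/\tau)+\eta/\theta .
\end{equation}

\emph{Step 5. Few points stop.} If $\rho(x)>0$, there is $s\in[\rho(x)/2,\rho(x)]$ such that either $(x,s)$ is not dense, or it is dense and $|\nu(x,s)-e_d|>\gamma$.

Cover the points of the first kind by balls $B(x_i,s_i)$ such that the $B(x_i,s_i/5)$ are disjoint. By \eqref{e:f2}, each smaller ball contains a piece of the graph of measure $\gtrsim s_i^n$. So these points have outer $\mu$-measure at most $\theta\sum s_i^n\lesssim\theta$.

At a point of the second kind, \eqref{e:F1} gives $|\nu(x,2\rho(x))-e_d|\ge\gamma/2$. By \eqref{e:f2} and the divergence theorem, the mean of $\nabla f$ on $B(x',\rho(x))$ has length $\gtrsim\gamma$. The graph over this ball lies in $B(x,2\rho(x))$. The $5r$-covering lemma and the growth of $\mu$ show that these points have outer measure $\lesssim\gamma^{-2}\int|\nabla f|^2$.

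By \eqref{e:energy}, we can choose $\theta,\tau,\eta$ so that the two bounds add up to less than $c_1/2$. Points with $\rho(x)=0$ lie on the graph, by \eqref{e:f2}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L1}]
Suppose $\HH^n(\cS\setminus\cJ)>0$. We use the existence of subsets of finite measure, the upper density theorem \cite[Chapters 6 and 8]{Ma95}, and Egorov's theorem. They give a compact set $E\subset\cS\setminus\cJ$ such that $\mu=c\,\HH^n|_E$ is nonzero and has growth for some $c>0$, and $\int_0^r\delta(x,s)^2\,ds/s\to0$ uniformly on $E$.

At some point of $E$ the upper density of $\mu$ is positive. Restrict $\mu$ to a suitable small ball about this point and rescale. The Graph Lemma gives a Lipschitz graph $\Gamma$ with $\HH^n(E\cap\Gamma)>0$.

Let $x\in E$ be a density point of $E\cap\Gamma$ at which $\Gamma$ is differentiable. The Flatness Lemma applies to $(x,r)$ for all small $r$, with $\theta$ fixed and $\tau\to0$ as $r\to0$. By \eqref{e:F2}, the resulting vectors approach the two unit normals of $\Gamma$ at $x$. Comparing \eqref{e:F1} at comparable radii shows that the sign is eventually constant. Hence $x\in\cJ$, a contradiction.
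\end{proof}

\section{Proof of Lemma \ref{L2}}\label{s:L2}

Let $E\subset\Gamma$ be as in Lemma \ref{l:structure}, and let $U$ be the region above $\Gamma$. By symmetry it is enough to study $\Omega^+$ in $U$. Let $\cW$ be the family of maximal dyadic cubes $Q\subset U$ with $\dist(Q,\Gamma)\ge20\ell_Q$. Choose $x_Q\in\Gamma$ nearest to $Q$, and let $\Gamma_Q=\Gamma\cap B(x_Q,\ell_Q)$. Then
\begin{equation}\label{e:whit}
20\ell_Q\le|y-x|\le45\ell_Q,\qquad y_d-x_d\ge19\ell_Q\qquad(y\in Q,\ x\in\Gamma_Q).
\end{equation}

The first half of the next proof is the spherical slicing estimate of \cite{FTV25}, which goes back to Mattila's theorem for planes \cite[Chapter 10]{Ma95}.

\begin{lemma}[Slicing Lemma]
Let $s>0$ with $s\ge d-3$. Let $Q\in\cW$, $\ell=\ell_Q$ and $G=E\cap\Gamma_Q$. If $\HH^n(G)\ge\frac12\HH^n(\Gamma_Q)$, then
\begin{equation}\label{e:key}
\frac{C_{s+1}(Q\setminus\Omega^+)}{\ell^{s+1}}\lesssim_s\frac1{\ell^n}\int_G\int_{20\ell}^{45\ell}a(x,r)\frac{dr}r\,d\HH^n(x)+\frac{|B_Q\setminus\Omega^+|}{\ell^d}.
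\end{equation}
\end{lemma}

\begin{proof}
Scale so that $\ell=1$. We first show that, for distinct $y,z\in Q$ and $h>0$,
\begin{equation}\label{e:trans}
\HH^n\big\{x\in\Gamma_Q:\big||x-y|-|x-z|\big|\le2h\big\}\lesssim h/|y-z| .
\end{equation}
Let $m=(y+z)/2$ and $e=(y-z)/|y-z|$. On the set in question, $|e\cdot(x-m)|\le t:=90h/|y-z|$. We may assume $t<1$. If $|e'|\le1/5$, then \eqref{e:whit} gives $|e\cdot(x-m)|\ge19|e_d|-45|e'|>1$, and the set is empty. Otherwise $e\cdot(x-m)$ increases at rate at least $1/5-1/100$ as $x\in\Gamma$ moves in the horizontal direction $e'$. Fubini's theorem gives \eqref{e:trans}.

Let $\mu$ be a probability measure on $K=Q\setminus\Omega^+$. Set $K_{x,r,h}=\{y\in K:||x-y|-r|\le h\}$, and let $\mu_{x,r,h}$ be the restriction of $\mu/2h$ to this set. Then $\int\|\mu_{x,r,h}\|\,dr=1$ for small $h$, and \eqref{e:trans} gives
\[
\int_G\int I_s(\mu_{x,r,h})\,dr\,d\HH^n(x)\lesssim I_{s+1}(\mu).
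\]
Since $\|\mu_{x,r,h}\|^2\le C_s(K_{x,r,h})I_s(\mu_{x,r,h})$, Cauchy--Schwarz yields
\[
I_{s+1}(\mu)^{-1}\lesssim\int_G\int C_s(K_{x,r,h})\,dr\,d\HH^n(x).
\]
Take the supremum over $\mu$ and let $h\downarrow0$. By dominated convergence,
\[
C_{s+1}(K)\lesssim\int_G\int_{20}^{45}C_s(K\cap\partial B(x,r))\,dr\,d\HH^n(x).
\]
By Corollary \ref{c:holes}(b) with $\rho=1/100$, the integrand is $\lesssim a(x,r)+A_r1_{B_Q\setminus\Omega^+}(x)$. The integral in $r$ of the last term is $\lesssim|B_Q\setminus\Omega^+|$.
\end{proof}

Newtonian capacity corresponds to $s=d-3$, which is allowed only when $d\ge4$. This is the sole source of the restriction in Theorem \ref{T2}.

For compact $F\subset E$ and $N\ge2$, let $\cW_N(F)=\{Q\in\cW:\ell_Q\le1,\ \dist(x_Q,F)\le N\ell_Q\}$. The sum of $\ell_Q^n$ over any one generation of $\cW_N(F)$ is bounded in terms of $N$ and $F$. Moreover
\begin{equation}\label{e:pack}
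\sum_{Q\in\cW_N(F)\setminus\cW_2(F)}\ell_Q^n<\infty .
\end{equation}
Indeed, for these cubes $\dist(\cdot,F)\approx_N\ell_Q$ on $\Gamma_Q$, so the sets $\Gamma_Q$ have bounded overlap.

By the density theorem and \eqref{e:jump}, for a.e.\ $x\in E$ and every $N$,
\begin{equation}\label{e:regular}
\ell_Q^{-n}\HH^n(\Gamma_Q\setminus E)+\ell_Q^{-d}|B_Q\setminus\Omega^+|\longrightarrow0\qquad\text{as }\ell_Q\to0
\end{equation}
within $\cW_N(\{x\})$. Call $F$ \emph{regular} if \eqref{e:regular} holds within $\cW_N(F)$ for every $N$. By Egorov's theorem, countably many regular sets cover almost all of $E$.

Finally, $\Gamma$ is differentiable at each $x\in E$. So for each $t$ there is $N$ such that, near $x$, the cone $X^+(x,\nu(x),t)$ is covered by cubes of $\cW_N(\{x\})$.

\begin{proof}[Proof of Lemma \ref{L2}]
By Lemmas \ref{L1} and \ref{l:structure}, we may work with $E\subset\Gamma$ as above and a regular set $F\subset E$.

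(a) We may assume that $\int_0^r\delta(x,t)^2\,dt/t\to0$ uniformly on $E$. Take $s$ from (P4). By \eqref{e:compare} and \eqref{e:regular}, the right side of \eqref{e:key} tends to $0$ as $\ell_Q\to0$ within each $\cW_N(F)$.

Suppose a small cube $Q\in\cW_N(F)$ is not contained in $\Omega^+$. By \eqref{e:regular} it meets $\Omega^+$, so it meets $\partial\Omega^+\subset\partial\Omega$. By (P4) and subadditivity, some $Q'\in\cW$ meeting $B_Q$ has $C_{s+1}(Q'\setminus\Omega^+)\gtrsim\ell_{Q'}^{s+1}$. This contradicts \eqref{e:key} once $\ell_Q$ is small. Hence, for $x\in F$, each cone $X^+(x,\nu(x),t)$ lies in $\Omega^+$ near $x$.

(b) We may assume that $\int_0^1a(x,r)\,dr/r$ is bounded on $E$. Let
\[
\kappa_Q=\ell_Q^{2-d}\capp(Q\setminus\Omega^+)\lesssim1 .
\]
Fix a small $\beta>0$. By \eqref{e:isocap} and \eqref{e:regular}, there is a small $\ell_0$ such that all $Q\in\cW_2(F)$ with $\ell_Q\le\ell_0$ satisfy $\ell_Q^{-d}|B_Q\setminus\Omega^+|\le\beta\ell_Q^{2-d}\capp(B_Q\setminus\Omega^+)$ and the hypothesis of the Slicing Lemma. For these cubes, \eqref{e:key} with $s=d-3$ gives
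\[
\kappa_Q\ell_Q^n\lesssim\int_{E\cap\Gamma_Q}\int_{20\ell_Q}^{45\ell_Q}a(x,r)\frac{dr}r\,d\HH^n(x)+\beta\sum_{Q'\cap B_Q\ne\emptyset}\kappa_{Q'}\ell_{Q'}^n .
\]
Let $\Sigma_t$ be the sum of the left side over $Q\in\cW_2(F)$ with $t\le\ell_Q\le\ell_0$. The integrals have a bounded sum, by bounded overlap. The cubes $Q'$ belong to $\cW_{N_0}(F)$ for a dimensional $N_0$. Those not counted in $\Sigma_t$ either appear in \eqref{e:pack} or lie in a bounded number of generations. Thus $\Sigma_t\le C_F+C\beta\Sigma_t$, with $C$ dimensional and $C_F$ independent of $t$.

Take $\beta=1/2C$, let $t\to0$, and use \eqref{e:pack} again. We get
\begin{equation}\label{e:sum}
\sum_{Q\in\cW_N(F)}\kappa_Q\ell_Q^n<\infty\qquad\text{for every }N.
\end{equation}
By Fubini's theorem, for a.e.\ $x\in F$ and every $N$, the sum of $\kappa_Q$ over $\cW_N(\{x\})$ is finite. Cover $X^+(x,\nu(x),t)\cap B(x,2^{-k})$ by such cubes, which have $\ell_Q\le2^{-k}$. Since $\sum_{2^{-k}\ge\ell_Q}2^{k(d-2)}\lesssim\ell_Q^{2-d}$, subadditivity shows that the Wiener series converges.
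\end{proof}

\section{Proof of Lemma \ref{L3}}\label{s:L3}

We first show that $\omega^+(E)>0$ whenever $E\subset\cT$ is Borel and $\HH^n(E)>0$. The argument for $\omega^-$ is the same. By \eqref{e:isocap}, $\cT\subset\cJ$, with the same vector $\nu$. So we may assume that $E\subset\Gamma$ is as in Section \ref{s:L2}. By \eqref{e:whit}, the cubes with $x\in\Gamma_Q$ lie in a fixed cone at $x$. After shrinking $E$, the sum of $\kappa_Q$ over those with $\ell_Q\le1$ is bounded for $x\in E$.

Fix a point $p$ high above $E$, and let $\omega_0$ be the harmonic measure of $U$ with pole $p$. Choose a regular set $F\subset E$ of positive measure such that $\omega_0(B(x,r))\le Cr^n$ for all $x\in F$ and $r>0$. Integrating over $E$, and using \eqref{e:regular} and \eqref{e:pack}, we obtain \eqref{e:sum}.

Run Brownian motion from $p$ until it leaves $U$. From any point of $\partial B_Q$, it exits through $\Gamma_Q$ with probability $\gtrsim1$, and it hits $Q\setminus\Omega^+$ with probability $\lesssim\kappa_Q$. By the strong Markov property, for $Q\in\cW_N(F)$ the path from $p$ hits $Q\setminus\Omega^+$ with probability $\lesssim\kappa_Q\,\omega_0(\Gamma_Q)\lesssim_N\kappa_Q\ell_Q^n$. By Borel--Cantelli, it almost surely hits only finitely many of these sets.

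Let $\Gamma$ be the graph of $f$, let $F'$ be the projection of $F$, and set
\[
U_F=\{y:y_d>f(y')+\dist(y',F')\}\subset U .
\]
This Lipschitz domain contains $p$, and near $F$ it is covered by $\cW_N(F)$ for a dimensional $N$. By (P5), with positive probability the path stays in $U_F$ until it reaches $F$. Almost every such path then lies in $\Omega^+$ during a final interval of time. By the Markov property at a rational time, $F$ has positive harmonic measure from some point of $\Omega^+$. Harnack's inequality gives $\omega^+(F)>0$.

Now let $x\in\cP$, so that $x\in\partial\Omega^+\cap\partial\Omega^-$. We argue as in \cite{FTV24}. Choose $R$ so that the poles lie outside $B(x,3R)$. Let $g_j^\pm\uparrow g^\pm$ be the Green functions of smooth exhaustions of $\Omega^\pm$, extended by zero, and let $J_j$ be the functional in (P2) for $g_j^\pm$. For a standard cutoff $\phi$ between $B(x,r)$ and $B(x,2r)$, with $2r<R$,
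\[
\omega^\pm(B(x,r))\le\int g^\pm\Delta\phi=-\lim_j\int\nabla g_j^\pm\cdot\nabla\phi .
\]
Cauchy--Schwarz and (P2) give
\[
r^{-2n}\omega^+(B(x,r))\,\omega^-(B(x,r))\lesssim\sup_jJ_j(2r)^{1/2}\le C_x\exp\Big(-\int_{2r}^Ra(x,t)\frac{dt}t\Big).
\]
Hence $x\in\cA$. \qed

\section{Proofs of Theorems \ref{T1} and \ref{T2}}\label{s:T12}

Suppose $\Omega^\pm$ are connected, $F$ is $n$-rectifiable, and $\HH^n|_F\ll\omega^\pm$ for both signs. Then
\begin{equation}\label{e:inP}
\HH^n(F\setminus\cP)=0 .
\end{equation}
To see this, we may assume that $F$ lies in a Lipschitz graph. The ratios $\HH^n(F\cap B(x,r))/\omega^\pm(B(x,r))$ have finite limits $\omega^\pm$-a.e., hence a.e.\ on $F$. The density theorem gives \eqref{e:inP}. Since $\cT\subset\cJ$ is rectifiable, Lemma \ref{L3} now shows that a.e.\ point of $\cT$ is in $\cP\subset\cA$.

\begin{proof}[Proof of Theorem \ref{T1}]
Rectifiability follows from Lemmas \ref{L1} and \ref{l:structure}, and Lemma \ref{L2}(a) answers Problem \ref{prob}. Conversely, a tangent point belongs to the set $\cT$ of one of the countably many pairs of components of $\Omega^+$ and $\Omega^-$. Passing to components can only increase $a$. Hence a.e.\ tangent point lies in $\cA\subset\cS$.
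\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By Lemma \ref{L2}(b) and the discussion above, $\cA$, $\cT$ and $\cP$ agree up to null sets, and $\HH^n|_\cA\ll\omega^\pm$. The measure $\HH^n|_\cA$ is $\sigma$-finite. By the Lebesgue decomposition, there is a null set $Z$ with $\omega^\pm\ll\HH^n$ on $\cA\setminus Z$. If $\omega^\pm$ were not mutually singular on the complement of $\cA\setminus Z$, this complement would contain a set $F$ as in (P3). By \eqref{e:inP}, almost all of $F$ would lie in $\cA$, and hence in $Z$. This contradicts $\HH^n(F)>0$.
\end{proof}

\section{Proof of Theorem \ref{T3}}\label{s:T3}

In $\R^3$, a ball of radius $q$ has capacity comparable to $q$, while the capacities of its spherical slices integrate to about $q/\log(1/q)$. Layers of tiny balls can therefore stop Brownian motion while hardly changing $a$. We attach such balls to a flat piece of boundary by thin stems, and we make the rest of the boundary unrectifiable. We identify $\R^2$ with $\{y_3=0\}$.

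\emph{Step 1. Rough solids.} Replace each segment of a simple polygonal arc by a sufficiently flat von Koch arc. The result is a nearby Jordan arc with the same endpoints, which has zero area and is purely $1$-unrectifiable. A surface of revolution with such a profile is purely $2$-unrectifiable. Indeed, by the coarea formula for the angular variable, a rectifiable subset is a.e.\ tangent to the meridian planes. It is then null by the area formula, because the profile has zero area.

By a \emph{rough solid} we mean a compact solid of revolution bounded by a disc in $\R^2$, its \emph{base}, and such a surface, its \emph{cap}. The cap is a topological disc and lies in $\{y_3>0\}$ except for its boundary circle. Let $\Omega_0$ be the interior of a rough solid with base $Y_0=\{|y'|\le3\}$ that is close to $Y_0\times[0,3]$. Let $p=(0,0,2)$.

Given $z\in\R^2$ and $w\ll q\ll t$, a \emph{nail} at $z$ is a rough solid with base $\{|y'-z|\le w\}$ that contains $\overline{B((z,t),q/2)}$ and is contained in
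\[
B((z,t),2q)\ \cup\ \{y:|y'-z|\le2w,\ 0\le y_3\le t\}.
\]
We call these two sets its \emph{head} and \emph{stem}.

\emph{Step 2. The domain.} Suppose $k-1$ generations of nails have been removed from $\Omega_0$, leaving $\Omega_{k-1}$. Let $Y_{k-1}$ be $Y_0$ minus their open bases. Its boundary $K_{k-1}$ in $\R^2$ is a finite union of circles, which is polar in $\R^3$. Choose $h_k>0$ so that Brownian motion from $p$ comes within $3h_k$ of $K_{k-1}$ with probability at most $2^{-k}$. Choose $t_k\le\min\{h_k,4^{-k}\}$ so that no existing cap meets
\[
\{y:\dist(y',K_{k-1})\ge h_k/2,\ 0<y_3\le2t_k\}.
\]
A point of this set is in $\Omega_{k-1}$ exactly when $y'\in Y_{k-1}$.

For small $s_k$ and $w_k$, to be chosen in Step 4, let $q_k=s_k^2/t_k$. Remove a nail with parameters $w_k,q_k,t_k$ at each $z\in s_k\mathbb Z^2\cap Y_{k-1}$ with $\dist(z,K_{k-1})\ge h_k$. There are $m_k\lesssim s_k^{-2}$ new nails. They are disjoint from each other and from the earlier caps.

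Let $\Omega^+=\bigcap\Omega_k$ and $Y=\bigcap Y_k$, and let $\Sigma$ be the union of $Y$ and all the caps. Map each base of a nail homeomorphically onto its cap, fixing the boundary circle, and fix the rest of $\partial\Omega_0$. The diameters of the nails tend to $0$, so this is a continuous bijection from $\partial\Omega_0$ to $\Sigma$. Thus $\Sigma$ is a topological sphere. The set $\Omega^+$ is open and $\Omega^+\cup\Sigma$ is compact. By the Jordan--Brouwer theorem, $\Omega^+$ is the inside of $\Sigma$. The outside $\Omega^-$ contains the lower half-space.

\emph{Step 3. The measures are singular.} Let $y\in\Omega^+$ satisfy $y_3=t_k$ and $\dist(y,K_{k-1})>3h_k$. Every lattice point within $t_k$ of $y'$ carries a nail. So $B(y,t_k/8)\setminus\Omega^+$ contains $\approx t_k^2/s_k^2$ balls of radius $q_k/2$, centered on a planar lattice. Spread mass $q_k$ uniformly over the boundary of each. The total mass is $\approx t_k$, and the potential is $\lesssim1+q_kt_k/s_k^2\lesssim1$. Their union therefore has capacity $\gtrsim t_k$, and Brownian motion from $y$ hits it before leaving $B(y,t_k/2)$ with probability at least an absolute $c>0$. Hence the harmonic measure $u(y)$ of $Y$ in $\Omega^+$ satisfies $u(y)\le1-c$.

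By Borel--Cantelli, almost every path from $p$ that exits $\Omega^+$ through $Y$ passes through such a point $y$ for every large $k$. By martingale convergence, $u$ tends to $1$ along almost every such path. Therefore $\omega^+(Y)=0$. Since $\Sigma\setminus Y$ is purely unrectifiable, (P3) gives $\omega^+\perp\omega^-$.

\emph{Step 4. The deficit is small.} Given $s_k$, choose $b_k>0$ with $\pi m_kb_k^2\le2^{-k}$, and require $w_k\ll b_k^2$. Let $E$ be the set of points of the closed unit disc that are, for every $k$, at distance at least $b_k$ from the centers $z$ of generation $k$. Then $E\subset Y$ is compact and $\HH^2(E)\ge\pi-1$.

Fix $x\in E$ and $r\le1$. Let $N_k(r)$ count the heads of generation $k$ that meet $\partial B(x,r)$. Then $N_k(r)=0$ for $r<t_k/2$, and $\int_0^1N_k\,dr\le4q_km_k\lesssim1/t_k$. A stem of generation $k$ meets the sphere only if $r\ge b_k/2$, and then in a set of diameter $\lesssim\sqrt{w_k}$.

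A subset of $\bS$ of small diameter $\epsilon$ has a Lipschitz cutoff, with values in $[0,1]$ and equal to $1$ near the set, whose squared $H^1$ norm is $\lesssim1/\log(1/\epsilon)$. Taking the maximum of such functions, we get a cutoff $\phi_k$ for the rescaled slices of all nails of generation $k$, with
\[
\|\phi_k\|_{H^1}\lesssim\zeta_k(r):=\Big(\frac{N_k(r)}{\log(t_k/q_k)}\Big)^{1/2}+\Big(\frac{m_k\,1_{\{r\ge b_k/2\}}}{\log(b_k/\sqrt{w_k})}\Big)^{1/2}.
\]
For $\epsilon>0$ and $j$ large, $(e_3-\epsilon)_+(1-\max_{k\le j}\phi_k)$ has compact support in $V^+(x,r)$; here $e_3$ is the third coordinate on $\bS$. Its $H^1$ distance from $(e_3-\epsilon)_+$ is $\lesssim\sum\zeta_k$. Use it in the Rayleigh quotient and let $\epsilon\to0$. This gives $\alpha^+\le1+C\sum\zeta_k$ whenever the sum is small. Since $\alpha^-\le1$, in all cases $a(x,r)\lesssim\sum_k\zeta_k(r)$.

Finally, by Cauchy--Schwarz,
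\[
\int_0^1\zeta_kW\,dr\lesssim\frac{\max_{[t_k/2,1]}W}{\big(t_k\log(t_k/q_k)\big)^{1/2}}+\frac{m_k^{1/2}\max_{[b_k/2,1]}W}{\big(\log(b_k/\sqrt{w_k})\big)^{1/2}} .
\]
Choose first $s_k$ and then $w_k$ so small that each term is at most $2^{-k}$. Summing over $k$ completes the proof. \qed

\end{document}
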